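\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bk}{\mathbf k}
\newcommand{\bt}{\mathbf t}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lx}{(\log x)}

\begin{document}
\title[Discorrelation with nilsequences]{Discorrelation of the M\"obius function with nilsequences in intervals of length $x^{17/31}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

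\begin{abstract}
We give a method for splitting small primes off a smooth variable in a short sum, with a power saving in the error. It turns every term of Heath-Brown's identity into Type I and Type II sums. We deduce that
\[
\sum_{x<n\le x+H}\mu(n)F(g(n)\Gamma)\ll H\lx^{-1/3+\delta}
\]
for all nilsequences as soon as $H\ge x^{17/31}$, where $17/31=0.548\ldots$. This improves the exponent $3/5$ for nilsequences, and the exponent $0.58$ of Pliego and Wang for linear phases. In the same range we prove a minor-arc estimate for polynomial phases over the primes. Under the generalized Riemann hypothesis we obtain Gowers uniformity of the primes for every exponent above $17/31$. No large value estimate is used.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns sums of the M\"obius function $\mu$ and the von Mangoldt function $\Lambda$ over an interval $(x,x+H]$, twisted by a polynomial phase or a nilsequence. The question is how small $H$ may be. We use the terminology of \cite[Section 2.3]{MSTT}. A \emph{$(d,A)$-nilsequence} is a sequence $\psi(n)=F(g(n)\Gamma)$ with $|F|\le1$ and $g$ polynomial, where $G/\Gamma$ has degree and dimension at most $d$, and both its complexity and the Lipschitz norm of $F$ are at most $\lx^A$.

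\begin{theorem}\label{t1}
Fix $d,A\ge1$ and $\delta>0$. If $x^{17/31}\le H\le x$, then every $(d,A)$-nilsequence $\psi$ satisfies
\[
\sum_{x<n\le x+H}\mu(n)\psi(n)\ll H\lx^{-1/3+\delta}.
\]
\end{theorem}

For linear phases, Zhan \cite{Zhan} obtained cancellation with the exponent $5/8$, Matom\"aki and Ter\"av\"ainen \cite{MT} with $3/5$, and Pliego and Wang \cite{PW} with $0.58$. For polynomial phases, Matom\"aki and Shao \cite{MS} obtained $2/3$. Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT} reached $3/5$ for all nilsequences, and in \cite{MPPTW} the saving at that exponent was raised to any power of $\log x$. The exponent $17/31$ is even below the exponent $11/20$ of \cite{MT} for the untwisted sum, which was lowered to $19/35$ in \cite{MPPTW}.

On the minor arcs we save any power of $\log x$, and we can also treat the primes.

\begin{theorem}\label{t2}
Fix $d,A\ge 1$. Let $x$ be large, let $x^{17/31}\le H\le x$ and $f\in\{\Lambda,\mu\}$, and let $Q$ be a real polynomial of degree at most $d$. Then
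\[
\Big|\sum_{x<n\le x+H}f(n)e(Q(n))\Big|\le H\lx^{-A},
\]
unless there are $1\le q\le\lx^{O(1)}$ and $|t|\le(x/H)^{d+1}\lx^{O(1)}$ with
\begin{equation}\label{tv}
\sum_{x<n\le x+H-q}\big|e(Q(n+q))(n+q)^{-it}-e(Q(n))n^{-it}\big|\le\lx^{O(1)}.
\end{equation}
For $d=1$ and $Q(n)=\alpha n$, the second alternative implies $\|q\alpha\|\le x\lx^{O(1)}/H^2$.
\end{theorem}

The linear case is \cite[Theorem 1.2]{PW} with $17/31$ in place of $0.58+\eps$.

The major arcs for $\Lambda$ include the prime number theorem in $(x,x+H]$, and our intervals are shorter than those of Guth and Maynard \cite{GM}. Here we use the generalized Riemann hypothesis (GRH) for Dirichlet $L$-functions. A proof of GRH by Alp\"oge and Claude was announced in November 2026; see \cite{Banks,Liu}. We keep it as a hypothesis so that its one use, in Proposition \ref{major}, stays visible. Let $\Lambda^\sharp(n)=\frac{\Pi}{\varphi(\Pi)}1_{(n,\Pi)=1}$, where $\Pi$ is the product of the primes below $\exp(\lx^{1/10})$.

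\begin{theorem}\label{t3}
Assume GRH, fix $d,A\ge1$, and let $f\in\{\Lambda-\Lambda^\sharp,\mu\}$. If $x^{17/31}\le H\le x$, then every $(d,A)$-nilsequence $\psi$ satisfies
\[
\sum_{x<n\le x+H}f(n)\psi(n)\ll H\lx^{-A}.
\]
\end{theorem}

It is classical that GRH handles linear phases for $H\ge x^{1/2+\eps}$, since these are short combinations of the functions $\chi(n)n^{it}$. That argument does not apply to a general quadratic phase.

\begin{corollary}\label{cor}
Fix $k\ge 1$ and $\delta>0$, and let $x^{17/31+\delta}\le H\le x^{1-\delta}$. Then $\|\mu\|_{U^k(x,x+H]}=o(1)$. Under GRH we also have $\|\Lambda-\Lambda^\sharp\|_{U^k(x,x+H]}=o(1)$, and the asymptotic formula of \cite[Theorem 1.7]{MSTT} for prime values of linear systems of finite complexity holds in this range.
\end{corollary}

In particular, under GRH the primes in every such interval contain the expected number of $k$-term progressions. The corollary follows from Theorems \ref{t1} and \ref{t3} by the arguments of \cite[Sections 9--10]{MSTT}, just as \cite[Theorem 1.1]{MPPTW} follows from the corresponding estimate at the exponent $3/5$. We do not repeat them.

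\subsection{Background and outline}
Put $T=x/H$. By \cite{MSTT}, a convolution can be compared with nilsequences if it has a smooth variable longer than $T$ (Type I), or if its variables fall into two groups that are both longer than $T$ (Type II). Every other term of Heath-Brown's identity has the shape
\[
\sum_{x<mnr\le x+H}\alpha(m)\beta(n)\psi(mnr),\qquad m,n\le T,
\]
with $r$ smooth. Five factors of size $x^{1/5}$ give the standard example. For linear phases Pliego and Wang treat such terms by large values of Dirichlet polynomials, but a general nilsequence has no useful expansion in characters.

We change the term instead. For a small power $P$ of $x$, we replace the weight $1$ on $r$ by the normalized number of primes $p\in(P,2P]$ dividing $r$. The prime can then be moved into $m$ or $n$, and finitely many repetitions give a Type II sum. Write $\theta(r)$ for the error in this replacement. It is the weight of the Tur\'an--Kubilius inequality, as in K\'atai's criterion \cite{Katai}. For our range of primes, however, $\theta$ is not small in mean square, so we need cancellation in the sum that contains it.

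To find it we cover the lattice points near $mnr=x$ by short polynomial curves $(m(j),n(j),r(j))$ with $r(j)$ linear. This develops the partition of a hyperbola into progressions in \cite{MSTT}. The curves are the edges of a graph whose vertices are the polynomials $m(j)$ and $n(j)$. Passing to closed walks removes $\alpha$ and $\beta$, and leaves the mean over $j$ of a nilsequence times $\prod_i\theta(r_i(j))$. This mean is small as soon as one $r_i$ is proportional to no other. Centred divisibility conditions cancel along closed walks in a similar way in the work of Helfgott and Radziwi\l\l\ \cite{HR}. Here the graph need only have large degree; we never have to show that it is an expander.

\subsection*{Limiting cases}
We do not reach the exponent $1/2$, which is the natural goal under GRH. The obstruction comes from terms in which $n$ is a little shorter than $T$, such as three factors near $x^{0.218}$ and one near $x^{0.347}$. The graph of Section \ref{s4} then has too few edges, and the substitute in Section \ref{s5} only just closes the gap.

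\subsection*{Organization of the paper}
Section \ref{s2} collects known results. Section \ref{s3} contains the closed walk argument, and Sections \ref{s4} and \ref{s5} construct the curves. Section \ref{s6} gives the reduction to Type I and Type II sums, and Section \ref{s7} treats the major arcs. The theorems are proved in Section \ref{s8}.

\subsection*{Notation}
Let $\eps>0$ be a sufficiently small absolute constant, and put
\[
X=x^{1/31},\qquad T=X^{14},\qquad Z=X^\eps,\qquad L=\lfloor Z^{1/2}\rfloor .
\]
In Sections \ref{s3}--\ref{s7} we take $H=X^{17}$. The exponent in $Z^{O(1)}$ is always absolute. Other implied constants may depend on $d,A,\delta$, and $c>0$ denotes a constant depending on $d$. We write $U\lessapprox V$ for $|U|\le x^{o(1)}V$. A function is \emph{divisor-bounded} if it is $O(\tau(n)^{O(1)}\lx^{O(1)})$. The symbol $|\sum_{n\in I}|^*$ denotes the largest modulus of the sum over a progression in $I$.

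\section{Preliminaries}\label{s2}

\subsection{Nilsequences}

\begin{lemma}[{\cite[Lemma B.5]{LSS}}]\label{direct}
If $|f|\le1$ and $\psi$ is a $(k,A)$-nilsequence, then $|\E_{j\le L}f(j)\psi(j)|\le\lx^{O(1)}\|f\|_{U^{k+1}[L]}^{c_k}$ for some $c_k>0$.
\end{lemma}

A \emph{Type I} function is $\alpha*1_J$, where $J$ is an interval and $\alpha$ is supported on $[1,X^{17}/Z]$. A \emph{Type II} function is $\alpha*\beta$, where $\alpha$ is supported on $[X^{14}Z^{1/2},X^{17}Z^{-1/2}]$. All coefficients are divisor-bounded.

\begin{lemma}[{\cite[Theorem 4.2]{MSTT}}]\label{inverse}
Let $y\asymp x$ and $X^{17}\le H\le y$. Let $\psi=F(g(\cdot)\Gamma)$ be a $(d,A)$-nilsequence with $F$ of mean zero, and suppose that $|\sum_{y<n\le y+H}f(n)\psi(n)|^*\ge H\lx^{-A}$.
\begin{enumerate}
\item[(i)] Suppose that $f$ is of Type I. Alternatively, suppose that $f$ is of Type II, that $G$ is non-abelian with one-dimensional centre, and that $F$ has a non-trivial central frequency of size at most $\lx^A$. Then some non-trivial horizontal character $\chi$ of size $\lx^{O(1)}$ satisfies $\|\chi\circ g\|_{C^\infty(y,y+H]}\le\lx^{O(1)}$.
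\item[(ii)] If $f$ is of Type II and $\psi=e(Q)$, then \eqref{tv} holds on $(y,y+H]$, with $q,t$ as in Theorem \ref{t2}.
\end{enumerate}
\end{lemma}

If $\psi=e(Q)$ and $Q(n)=\sum\alpha_j(n-\lfloor y\rfloor)^j$, then (i) gives $\|q\alpha_j\|\le\lx^{O(1)}H^{-j}$ for all $j\ge1$ and some $q\le\lx^{O(1)}$. So \eqref{tv} holds with $t=0$.

\subsection{Lattice points}
A \emph{box} is a parallelepiped $\cB\subset\mathbb R^k$ centred at the origin, with $k\le4$. Put $\|\bk\|_\cB=\sup_{\bt\in\cB}|\bk\cdot\bt|$. We call $\cB$ \emph{thick} if $\|\bk\|_\cB\ge Z$ for every non-zero $\bk\in\Z^k$.

\begin{lemma}\label{lattice}
\begin{enumerate}
\item[(i)] A translate of $\cB$ contains $\ll\vol(\cB)\,\#\{\bk\in\Z^k:\|\bk\|_\cB\le1\}$ lattice points.
\item[(ii)] If $\cB$ is thick and $\lambda\gg1$, a translate of $\lambda\cB$ contains $(1+O(1/Z))\vol(\lambda\cB)$ lattice points.
\item[(iii)] If $\cB$ is thick, a given coordinate is divisible by $q$ for a proportion $O(q^{-1/4}+1/Z)$ of its lattice points.
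\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply Poisson summation to a Fej\'er majorant. If $\cB$ is thick, Mahler's transference theorem \cite[Chapter VIII]{Cassels} gives a basis of $\Z^k$ inside $O(1/Z)\cB$, and (ii) follows. For some basis vector $\mathbf b$, the given coordinate has order at least $q^{1/4}$ modulo $q$. The translates of the set in (iii) by $i\mathbf b$, for $0\le i<\min(q^{1/4},Z)$, are disjoint and lie in $O(1)\cB$.
\end{proof}

\begin{lemma}\label{complete}
Let $m,m'\asymp M$ and $r,r'\asymp R$, where $M,R\le x$. If $m$ and one of $r,r'$ are given, there are $\lessapprox h$ choices of the other two variables with $0<|mr-m'r'|\ll h$.
\end{lemma}
\begin{proof}
If $r$ is given, use the divisor bound. If $r'$ is given, put $q=(m,r')$. The difference takes $O(h/q)$ values, and each of them determines $r$ modulo $r'/q$.
\end{proof}

\section{Extracting a small prime factor from a smooth variable}\label{s3}

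Fix $d$, and let $P=x^\kappa\le Z$ with $\kappa>0$ sufficiently small in terms of $d$. Let $\cP$ be the set of primes in $(P,2P]$ and put $\mathcal L=\sum_{p\in\cP}1/p\asymp1/\log x$. Then
\begin{equation}\label{split}
1=\theta(r)+\frac1{\mathcal L}\sum_{p\in\cP}1_{p\mid r},\qquad\text{where}\quad\theta(r)=\frac1{\mathcal L}\sum_{p\in\cP}\Big(\frac1p-1_{p\mid r}\Big).
\end{equation}

A function $f$ is \emph{negligible} if $\sum_{n\in I}f(n)\psi(n)\ll Hx^{-c}$ for every fixed $A$, every $(d,A)$-nilsequence $\psi$, and every interval $I\subset[x,3x]$ of length at most $H$. Since $d$ is arbitrary, we may use additive characters to impose a congruence on $n$ as well.

A \emph{triple} is a convolution $\alpha*\beta*\varsigma$ of the following kind. The functions $\alpha,\beta$ are divisor-bounded and supported on $m\asymp M$ and $n\asymp N$. The third is $\varsigma(r)=1_J(r)r^{it}$, where $J$ is an interval of numbers $r\asymp R$ and $|t|\le x^4$. We require $MNR=x$ and $M,N,R\le TZ$, and we order the factors so that $M\le N$. Write
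\[
M=TX^{-u},\qquad N=TX^{-v},\qquad R=X^s,\qquad h=H/N=X^{3+v}.
\]
Thus $u\ge v\ge-\eps$ and $s=3+u+v$. The triple \emph{splits} if $\alpha*\beta*(\theta\varsigma)$ is negligible.

A \emph{form} is an integer polynomial $r+gj$ with $0<|r|,|g|\le x$ such that no prime of $\cP$ divides $(r,g)$. Its \emph{root} is $-r/g$.

\begin{lemma}\label{private}
Let $k,k'=O_d(1)$. Let $\ell_1,\dots,\ell_{k'}$ be forms, and suppose that the root of $\ell_1$ differs from all the other roots. Then for every interval $J$,
\[
\Big\|1_J(j)\prod_i\theta(\ell_i(j))\Big\|_{U^k[L]}^{2^k}\lessapprox P^{-1}.
\]
\end{lemma}
\begin{proof}
Write $\ell_i=r_i+g_ij$. Expand the norm and each $\theta$. This attaches a prime to every pair $(i,\omega)$ with $\omega\in\{0,1\}^k$. We must average the product of the factors $1/p-1_{p\mid\ell_i(j+\omega\cdot\mathbf h)}$ over $(j,\mathbf h)$ in a convex body. Up to a total error $O(P^{O_d(1)}/L)$, which is $O(1/P)$ for small $\kappa$, each average is a bounded constant times a product of complete averages modulo the distinct primes involved.

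Each event $p\mid\ell_i(j+\omega\cdot\mathbf h)$ has probability at most $1/p$, so each local average is $O(1/p)$. Consider the prime $p$ attached to $(1,\mathbf 0)$. Only $O(1)$ primes of $\cP$ divide $g_1\prod_{i>1}(r_1g_i-r_ig_1)\ne0$. For any other prime, the event $p\mid\ell_1(j)$ has probability $1/p$, and its intersection with each other event has probability at most $p^{-2}$. The local average is then $0$ if $p$ is used only once, and $O(p^{-2})$ otherwise. So, for each pattern of coincidences among the primes, the sum over this prime is $O(1/P)$ and the other sums are $O(1)$.
\end{proof}

\begin{lemma}[Closed walks]\label{walk}
Let $\mathcal C$ be a finite set with positive weights $w$ of total mass $\lessapprox W$. Suppose that each $\gamma\in\mathcal C$ has two \emph{ends} $v_i(\gamma)\in\cV_i$, where $|\cV_i|\le x^3$, and carries one form, or two forms with distinct roots. Let $K_\gamma(j)$ be the product of
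\begin{itemize}
\item $\theta(\ell(j))$ over the forms $\ell$ of $\gamma$,
\item an $(O_d(1),O(1))$-nilsequence and a constant $\lessapprox1$, and
\item the indicator function of a union of $O(1)$ intervals.
\end{itemize}
Suppose that, for $i=1,2$, all $v\in\cV_i$ and all $\varrho\in\mathbb Q$,
\begin{equation}\label{spread}
w\{\gamma:v_i(\gamma)=v,\ \varrho\text{ is a root of }\gamma\}\le X^{-1/200}\,W/|\cV_i| .
\end{equation}
Then, for any functions $a_j,b_j\lessapprox1$,
\[
\E_{j\le L}\sum_\gamma w(\gamma)K_\gamma(j)a_j(v_1(\gamma))b_j(v_2(\gamma))\ll Wx^{-c}.
\]
\end{lemma}
\begin{proof}
We may assume that the total mass is at least $WX^{-1/800}$ and that $|a_j|,|b_j|\le1$. Normalize $w$ to a probability measure, and let $S$ be the normalized sum. Define $A_j:L^2(\cV_2)\to L^2(\cV_1)$ by $A_jb(v)=\E[K_\gamma(j)b(v_2(\gamma))\mid v_1(\gamma)=v]$. Let $l$ be a large absolute constant. By the spectral theorem and Jensen's inequality,
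\[
\|A_jb_j\|^{2l}\le\langle(A_j^*A_j)^lb_j,b_j\rangle=\E_\pi\,\overline{b_j(v)}\,b_j(v')K_\pi(j).
\]
Here $\pi$ is the stationary random walk with $2l$ edges, $v,v'\in\cV_2$ are its first and last vertices, and $K_\pi$ is the product of the $K_\gamma$ along $\pi$, alternately conjugated. Let $\pi'$ be a copy of $\pi$ that is conditionally independent given $(v,v')$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{trace}
|S|^{4l}\le\E_j\|A_jb_j\|^{4l}\le\E_{\pi,\pi'}\big|\E_{j\le L}K_\pi(j)\overline{K_{\pi'}(j)}\big|.
\end{equation}

Call a vertex of $\cV_i$ \emph{light} if its original weight is below $X^{-1/400}W/|\cV_i|$. By \eqref{spread}, a step from any other vertex has a prescribed root with probability at most $X^{-1/400}$. So, outside an event of probability $O(X^{-1/800})$, the walk $\pi'$ avoids light vertices and all its roots are distinct.

Given $\pi$, an unconditioned walk from $v$ avoids light vertices and uses only roots of $\pi$ with probability at most $(4lX^{-1/400})^{2l}$. Conditioning on the last vertex multiplies this by at most $1/p(v,v')$, where $p$ is the transition probability in $2l$ steps. Also $\E_\pi[1/p(v,v')]\le|\cV_2|\le x^3$. So for large $l$ the walk $\pi'$ has this property with probability $O(1/x)$.

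Hence, with probability $1-O(X^{-1/800})$, some root occurs exactly once in $\pi$ and $\pi'$ together. Lemmas \ref{direct} and \ref{private} then bound the inner mean in \eqref{trace} by $x^{-c}$.
\end{proof}

In our applications $\mathcal C$ consists of \emph{curves}, that is, vectors of integer polynomials of bounded degree. We say that the weights \emph{cover} a set $\cE$ of lattice points if
\begin{equation}\label{cover}
\sum_{\bz\in\cE}\big|1-w\{\gamma:\gamma(j)=\bz\}\big|\ll Wx^{-c}\qquad(1\le j\le L).
\end{equation}
For $\Phi\lessapprox1$ supported on $\cE$, the sum of $\Phi$ then equals $\E_j\sum_\gamma w(\gamma)\Phi(\gamma(j))+O(Wx^{-c})$. We may delete curves of total weight $O(Wx^{-c})$.

The factors of $\Phi$ will have the shape required in Lemma \ref{walk}. Indeed, if $z(j)$ is an integer polynomial of degree at most $k$, then $\psi(z(j))$ is a nilsequence for the filtration $G_{\lceil i/k\rceil}$, and $1_I(z(j))$ is the indicator of $O(1)$ intervals. Our forms will satisfy $|g/r|\le X^{-2}$, so $(r+gj)^{it}$ is a polynomial phase of degree $100$ up to $O(1/x)$.

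\section{Covering by polynomial curves}\label{s4}

\begin{proposition}\label{curves}
A triple splits in each of the following cases.
\begin{enumerate}
\item[(a)] $s\ge7.01$ and $v\ge0.51$.
\item[(b)] There are $K\in\{1,2\}$, $D\in\{2,3,4\}$ and $\sigma\ge14.01/(D+1)$ such that
\[
v+Ku+0.01\le\sigma\le\min(s,7)-0.01,\qquad
2s-\sigma-0.01\ge\begin{cases}(D+1)u&(K=1),\\ Du+(D+1)v&(K=2).\end{cases}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ be the left endpoint of $I$, and put $\delta_e=T^{-1}Z^{-e}$. In case (a) take $K=D=1$, $\sigma=7$ and $\eta=\delta_2^{1/2}$. In case (b) take $\eta=X^{-\sigma}$.

If $K=1$, let $\cE$ be the set of points $(n,m,r)$ in the sum, and put $W=H$. If $K=2$, we first apply the Cauchy--Schwarz inequality in $n$, which removes $\beta$. Then $\cE$ consists of points $(n,m,r,m',r')$ with $nmr,nm'r'\in I$, and we put $W=Hh$. In either case we must bound the sum over $\cE$ by $Wx^{-c}$. Define $\cE^+$ like $\cE$, with larger implied constants in the sizes of the variables and with $I$ replaced by $[y-2H,y+2H]$. Then $|\cE^+|\lessapprox W$.

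\smallskip\emph{Step 1: the curves.} We take $n,m,m'$ to be polynomials of degree at most $D$, with $r$ linear and $r'$ constant. In case (a) with $M<X^{7.01}$ we also take $m$ constant, and say that $m$ is \emph{frozen}. For $z(j)=\sum z_ej^e$ write $\log(z(j)/z_0)=\sum_{e\ge1}\lambda_e(z)j^e$. Put $\eta_e=\max(\eta^e,\delta_{e+1}/\eta)$, so that $\eta_1=\eta$. A curve is \emph{admissible} if
\begin{equation}\label{adm}
|\lambda_1(r)|\le\eta,\qquad|\lambda_e(n)|\le\eta_e,\qquad|\lambda_e(nmr)|,\ |\lambda_e(nm'r')|\le\delta_e\qquad(1\le e\le D).
\end{equation}
We omit the first condition if $m$ is frozen, and the last if $K=1$.

We have $\eta_e\eta_f\le\eta_{e+f}$ and $\eta_{e+1}\le\eta_e/Z$, and also $\delta_e\le\eta_e$ and $\eta^{D+1}\le\delta_{D+1}$. Hence each coordinate $z$ of an admissible curve has $z_e/z_0\ll\eta_e$ for $e\le D$. A product of two or more $\eta_f$ whose indices sum to $e>D$ is at most $\delta_e$. So $|\lambda_e(z)|\le O(1)^e\delta_e$ for $e>D$. Consequently, moving the origin of $j$ by at most $L$ changes each left side of \eqref{adm} by $O(Z^{-1/2})$ times its right side. Also $\gamma(j)\in\cE$ implies $\gamma(0)\in\cE^+$ for $|j|\le L$.

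Fix $\gamma(0)=\bz$. Now $\lambda_e(z)-z_e/z_0$ depends only on coefficients of lower order. So, given those, \eqref{adm} confines the vector of coefficients of order $e$ to a translate of a box $\cB_e(\bz)$. Its volume $V_e(\bz)$ is a constant times a monomial in $\bz$. Up to factors $Z^{O(1)}$,
\[
V_1=R\eta\cdot N\eta(M/T)^K,\qquad V_e=N\eta_e(M/T)^K\quad(e\ge2),
\]
except that $V_1=NR\eta/T$ if $m$ is frozen.

Let $\cB^\flat(\bz)$ be $\cB_D(\bz)$ with $\eta_D$ replaced by $\eta_\flat=\delta_{D+1}/\eta$; for $D=1$ this changes nothing. We call the coordinates that occur in this box \emph{active}. By our hypotheses, each active coordinate exceeds $X^{0.005}/\eta_\flat$, and $\vol\cB^\flat\ge X^{0.005}$. Call $\bz\in\cE^+$ \emph{good} if $\cB^\flat(\bz)$ is thick, and \emph{bad} otherwise. At a good point every $\cB_e$ is thick; for $e=1<D$ this also uses $R\eta\ge X^{0.01}$. So there are $(1+O(1/Z))\prod_eV_e$ admissible curves based at it. We give each of them the weight $1/\prod_eV_e(\bz)$.

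\smallskip\emph{Step 2: bad points are rare.} Since $\eta_\flat^2\le\delta_D$, the boxes $\cB^\flat(\by)$ and $\cB^\flat(\bz)$ agree up to bounded dilation when $\by\in\bz+\cB^\flat(\bz)$. Let $\mathcal Y\subset\cE^+$ be a set of points with the same inactive coordinates. Lemma \ref{lattice}(i) gives
\begin{equation}\label{count}
|\mathcal Y|\ll\int_{\bigcup_{\bz\in\mathcal Y}(\bz+\cB^\flat(\bz))}\#\{\bk:\|\bk\|_{\cB^\flat(\by)}\le1\}\,d\by .
\end{equation}
Near a bad point, the integrand is at most twice the number of $\bk\ne0$ with $\|\bk\|_{\cB^\flat(\by)}\ll Z$. The real region in which the products are $y+O(H)$ has volume $O(W)$ after summing over the inactive coordinates. We bound the mean number of such $\bk$ on this region. Put $E=Z^{O(1)}/\eta_\flat$.

Let $K=1$, with active coordinates $z_1,\dots,z_k$. The condition on $\bk$ gives $|k_iz_i|\le TZ^{O(1)}$ and $|k_iz_i-k_1z_1|\le E$. All $k_i$ are then non-zero, and the $|k_iz_i|$ have a common size $Y$. There are $O(Y^k/\prod z_i)$ such vectors, and each is allowed on a proportion $O((E/Y)^{k-1})$ of the region. Summing dyadically, the mean is at most $Z^{O(1)}/\vol\cB^\flat$.

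Let $K=2$. The condition gives $|k_2|,|k_3|\le Z^{O(1)}T/M$ and
\[
\big|k_1n-(y/n)(k_2/r+k_3/r')\big|\le E.
\]
If $k_1\ne0$, this holds on a proportion $O(E/(|k_1|N))$ of the region. These vectors contribute at most $Z^{O(1)}/\vol\cB^\flat$. If $k_1=0$, then $k_2k_3\ne0$ and $k_2r'+k_3r\ll ER/M$. By the divisor bound there are at most $Z^{O(1)}R(T/M)(1+ER/M)$ such quadruples $(r,r',k_2,k_3)$. On dividing by $R^2$, their contribution is at most $Z^{O(1)}(1/h+1/\vol\cB^\flat)$.

In all cases there are $O(WX^{-0.004})$ bad points.

\smallskip\emph{Step 3: the curves cover $\cE$.} Fix a point $\bz'$ and $0<|j|\le L$. Consider the curves that satisfy \eqref{adm} with doubled right sides, have $\gamma(0)$ good, and have $\gamma(j)=\bz'$. We claim that there are at most $Z^{O(1)}\prod_eV_e$ of them.

The non-constant coordinates of $\gamma(0)$ are within a factor $1+O(L\eta)$ of those of $\bz'$. The integrand in \eqref{count} equals $1$ near good points, so there are at most $Z^{O(1)}V_1$ choices of $\gamma(0)$. This determines $r(j)$. For $e<D$, the value $n(j)$ and the lower coefficients determine $n_e$ up to $O(LN\eta_{e+1})$. So the remaining coefficients of order $e$ lie in a translate of $O(Z)\cB_{e+1}$, and there are at most $Z^{O(1)}V_{e+1}$ choices for them. The coefficients of order $D$ are then determined. This proves the claim.

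By Step 1 and Lemma \ref{lattice}(ii), the admissible curves that pass through a good point of $\cE$ at time $j$ would have weight $1+O(Z^{-1/2})$ if bad base points were allowed. Apply the claim with the two times exchanged. The curves lost through a bad base point have total weight at most $Z^{O(1)}WX^{-0.004}$. By the claim itself, the same bound holds for the weight arriving at bad points. This proves \eqref{cover}.

\smallskip\emph{Step 4: the roots.} Delete the curves with $(r_0,r_1)>P$. By Lemma \ref{lattice}(iii) and the divisor bound, their weight is $\lessapprox WP^{-1/4}$. If $K=2$, delete also those with $mr=m'r'$ at $j=0$, whose weight is $\lessapprox H=W/h$. Each remaining curve carries the single form $r(j)$, and a root belongs to at most $P$ such forms.

If $K=1$, the ends are the polynomials $m(j)$ and $n(j)$. Each has $O(N\prod_eN\eta_e)$ possible values. Since $M,N\le TZ$, one end and $r(j)$ determine the other end up to $Z^{O(1)}$ choices. So the left side of \eqref{spread}, divided by $W/|\cV_i|$, is at most
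\[
Z^{O(1)}\frac{N\prod_eN\eta_e}{H\prod_eV_e}=Z^{O(1)}X^{(D+1)u+\sigma-2s}.
\]
The exponent is at most $-0.01$; in case (a) it equals $1-2v$. If $m$ is frozen, the exponent is instead $8-u-2v<-0.01$.

If $K=2$, the ends are $m(j)$ and $m'(j)$. By Lemma \ref{complete}, one end and $r(j)$ leave at most $Z^{O(1)}h$ base points, and then the curve is determined. The same ratio is at most
\[
Z^{O(1)}\frac{M\prod_eM\eta_e}{H\prod_eV_e}=Z^{O(1)}X^{Du+(D+1)v+\sigma-2s}.
\]
So \eqref{spread} holds in all cases, and Lemma \ref{walk} completes the proof.
\end{proof}

\begin{corollary}\label{region}
A triple splits if $s\le5.9$, or if $3v\ge\min(s,7.01)-4.31$.
\end{corollary}
\begin{proof}
For $s\ge7.01$ use case (a). Otherwise use case (b) with the following parameters. The inequalities follow on substituting $u=s-3-v$.
\[
\begin{array}{l|ccc}
\text{range}&K&D&\sigma\\\hline
4.8\le s\le7.01,\quad 3v\ge s-4.31&1&2&4.68\\
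4.8\le s\le5.9,\quad 3v<s-4.31&2&2&\min(s,6-v)-0.05\\
3.8\le s\le4.8,\quad v\ge0.4&1&3&3.7\\
3.8\le s\le4.8,\quad v<0.4&2&3&3.7\\
s\le3.8&1&4&2.9
\end{array}
\]
\end{proof}

\section{Sums close to the Type II range}\label{s5}

When $v$ is small and $s$ is large, we use pairs of nearby points and translate both by the same vector. The variable $n$ follows a quadratic polynomial, and we use Weyl sums to keep it integral.

\begin{proposition}\label{near}
A triple splits if $v\le0.51$ and $X^{6.74}\le M\le X^{8.95}$.
\end{proposition}

\begin{proof}
Let $y$ be the left endpoint of $I$. Put $\rho=N/T=X^{-v}\le Z$ and $U=MT^{-1/3}$. Note that $R\ge X^{8}$.

\smallskip\emph{Step 1: differencing.} Let $S$ be the sum to be bounded. Put $A_0=\lfloor ZM/h\rfloor$ and $\phi_n(m)=\alpha(m)\sum_r(\theta\varsigma)(r)(1_I\psi)(nmr)$. The Cauchy--Schwarz inequality in $n$ and van der Corput's inequality in $m$ give
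\[
|S|^2\lessapprox\frac HZ\sum_{|a|<A_0}\Big(1-\frac{|a|}{A_0}\Big)\sum_{n,m}\phi_n(m)\overline{\phi_n(m-a)}.
\]
The terms are indexed by points $(n,m,r,m',r')$ with $m'=m-a$ and $r'=r+b$, where
\[
\Delta=mr-m'r'=ar-bm'=ar'-bm
\]
satisfies $|\Delta|\le Ch$ for a constant $C$. There are $\lessapprox H$ terms with $\Delta=0$, and these include all terms with $a=0$.

By symmetry we may take $a>0$ in a dyadic range $a\asymp A_1$. Then $b\asymp B_1=A_1R/M$. There are $\lessapprox A_1Rh$ quadruples $(m,r,m',r')$, each with $O(Z)$ values of $n$. So the ranges $A_1\le\rho M/(Z^2h)$ contribute $\lessapprox H$. For each other range it suffices to bound the sum by $Wx^{-c}$, where $W=\rho A_1Rh\ll ZH$.

Put $V=Uh/A_1$. From $\rho/(Z^2h)\le A_1/M\ll Z/h$ and our hypotheses,
\begin{equation}\label{sizes}
X^{1.3}\le V\le X^{2.9},\qquad\min\big(V,\,U,\,UR/M,\,N^{1/2}T^{-1/3}\big)\ge X^{0.03}\rho^{-4}.
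\end{equation}
For fixed $a,b,q$, solving the linear equation for each non-zero value of $\Delta$ gives
\begin{equation}\label{strip}
\#\{(m,r):m\asymp M,\ 0<|\Delta|\ll h,\ q\mid r\text{ or }q\mid r'\}\ll h+hM/(A_1q).
\end{equation}

Let $\cB=\{(t,g):|t|\le U,\ |ag-bt|\le Ch\}$, a box of area $\asymp V$. By \eqref{sizes}, a non-zero lattice point of $V^{-3/4}\cB$ has $tg\ne0$. By the divisor bound, such a point exists for $\lessapprox A_1B_1V^{-1/2}$ pairs $(a,b)$. We may discard these pairs, by \eqref{sizes} and \eqref{strip}. For the others, Minkowski's second theorem shows that $Z^{-2}\cB$ is thick.

\smallskip\emph{Step 2: the curves.} Fix $(a,b)$. Cut the strip $|\Delta|\le Ch$ in the $(m,r)$-plane into \emph{cells} $m_0-U<m\le m_0+U$, with an offset to be chosen later. Each cell is a translate of $\cB$. Over all $(a,b)$ there are $O(W/(\rho V))$ cells. With $G(m)=ay/(bm(m-a))$ we have
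\[
\frac y{mr}=G(m)\Big(1+\frac\Delta{bm'}\Big)^{-1},\qquad\frac\Delta{bm'}\ll T^{-2/3}.
\]
So on the cell $y/(mr)=f_0(m,r)+O(\rho)$, where $f_0$ is an affine function plus $\xi(m-m_0)^2$, and $\xi=G''(m_0)/2$. Let $\cS$ be the set of integer points $(n,m,r)$ with $(m,r)$ in the concentric double of the cell and $|n-f_0(m,r)|\le C'\rho$, for a large constant $C'$.

Let $\omega\ge0$ be a smooth bump function adapted to $Z^{-1}\cB$, with sum $1$ over $\Z^2$. Let $\chi\ge0$ be smooth, even, supported on $[-1,1]$, and of integral $1$. Put $\rho'=\rho/Z^2$ and $\chi_*(z)=\chi(z/\rho')/\rho'$. For $(n,m,r)\in\cS$, $\bt=(t,g)\in\Z^2$ and $n_1,n_2\in\Z$, give the curve
\[
(n+n_1j+n_2j^2,\ m+tj,\ r+gj,\ m'+tj,\ r'+gj)
\]
the weight $\omega(\bt)\,\chi_*(n_1-\nabla f_0(m,r)\cdot\bt)\,\chi_*(n_2-\xi t^2)$. Define
\[
\mathcal N_j(m,r)=\sum_{k_1,k_2\in\Z}\hat\chi(k_1\rho')\hat\chi(k_2\rho')\sum_\bt\omega(\bt)\,e\big(k_1\nabla f_0(m,r)\cdot\bt+(k_2-2jk_1)\xi t^2\big).
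\]
By Poisson summation, $\mathcal N_0$ is the weight based at a point of $\cS$. For $1\le j\le L$, $\mathcal N_j$ is the weight passing at time $j$ through a point of our sum that lies in the cell. We may truncate to $|k_1|,|k_2|\le Z^3/\rho$.

\smallskip\emph{Step 3: Weyl sums.} Let $\mathfrak B$ be the set of real $\vartheta$ with $\|\vartheta t\|\le1/10$ for all lattice points $(t,g)\in Z^{-2}\cB$. Let $\pi(k)$ be the proportion of lattice points $(t,g)\in6\cB$ with $2k\xi t\in\mathfrak B$.

Let $\ell$ be a real linear function. By repeated summation by parts, the sum of $e(\ell(\bt))$ against a bump function at a scale between $Z^{-1}\cB$ and $3\cB$ is $O(x^{-10})$, unless $\|\ell(\bt)\|\le1/20$ at every lattice point of $Z^{-2}\cB$. For $k\ne0$ this has two consequences.
\begin{itemize}
\item By Weyl differencing, a smoothly weighted mean of $e(k\xi t^2+\ell(\bt))$ is $\ll Z^{O(1)}\pi(k)^{1/2}$.
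\item For fixed $\ell$, we have $\sum_\bt\omega(\bt)e(k\nabla f_0(m,r)\cdot\bt+\ell(\bt))\ll x^{-10}$ for all but $O(\pi(k)V)$ points of the doubled cell. Indeed, the difference of two exceptional points is counted by $\pi(k)$.
\end{itemize}
Put $E=Z^{O(1)}\rho^{-1}\sum_{1\le k\le Z^4/\rho}\pi(k)^{1/2}$, with a large absolute exponent. The first consequence and a Fourier expansion in $n$ give $|\cS|\ll\rho V(1+E)$. In $\mathcal N_j-1$, use the first consequence when $k_2\ne2jk_1$, and the second otherwise. We obtain
\begin{equation}\label{err}
\sum_\cS|\mathcal N_j-1|\ll\rho V(E+E^2)\qquad(0\le j\le L).
\end{equation}

We now average over $m_0$. We have $|d\xi/dm_0|\asymp N/M^3$. Also $1_{\mathfrak B}(\vartheta)\ll|\E\,e(\vartheta t)|^2$, the mean being over the lattice points of $Z^{-2}\cB$. Use a Fej\'er majorant in $\xi$. Then the mean of $\pi(k)$ is bounded by a constant times the probability that $t''(t-t')\ll M^2/N$. Here $t,t'$ come from lattice points of $Z^{-2}\cB$ and $t''$ from one of $6\cB$. One of the two factors is $O(MN^{-1/2})$, so this probability is at most
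\[
Z^{O(1)}V^{-1}\#\{(t,g)\in\Z^2\cap6\cB:t\ll MN^{-1/2}\}.
\]
On average over $(a,b)$, the count is $\lessapprox1+h/A_1+h/B_1+MN^{-1/2}h/A_1$. The first three terms come from $tg=0$, and the last comes from the divisor bound. By \eqref{sizes}, the mean of $\pi(k)$ is at most $Z^{O(1)}X^{-0.03}\rho^4$.

So we can choose the offsets to make the mean of $E^2$ over all cells $O(X^{-0.02})$. By \eqref{err}, the curves have total weight $O(W)$, and they cover the points of their own cells with total error $O(WX^{-0.01})$. Restricting a curve to its cell restricts $j$ to an interval.

\smallskip\emph{Step 4: the roots.} First delete the curves for which some $p\in\cP$ divides both $g$ and $rr'$. Detect $p\mid g$ by additive characters. Step 3 shows that the weight with $p\mid g$ based at a point is $\sum_{p\mid g}\omega(\bt)\ll P^{-1/4}$, with an error as in \eqref{err}. Only $O(1)$ primes of $\cP$ divide $rr'$. So the deleted weight is $O(WP^{-1/4}+PWX^{-0.01})$.

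Next put $q_0=\rho^{-3}X^{0.03}$. Delete the curves with $\Delta=0$ at $j=0$, with $g=0$, or with $(g,r)>q_0$ or $(g,r')>q_0$. A quadruple and a step $\bt$ together carry weight at most $Z^{O(1)}/(\rho^2V)$. By \eqref{strip} and the divisor bound, the number of such pairs that we delete is
\[
\lessapprox A_1RhV\Big(\frac1h+\frac1V+\frac M{UR}+\frac{A_1}M+\frac1{q_0}\Big).
\]
Their weight is therefore at most $Z^{O(1)}X^{-0.03}W$.

Each remaining curve carries the forms $r+gj$ and $r'+gj$, whose roots differ since $b\ne0$. Its ends are $m+tj$ and $m'+tj$, so $|\cV_i|\ll MU$. A root belongs to $O(q_0)$ of these forms. By Lemma \ref{complete}, an end and a form leave $\lessapprox h$ quadruples. So the left side of \eqref{spread}, divided by $W/|\cV_i|$, is at most
\[
Z^{O(1)}\frac{q_0h}{\rho^2V}\cdot\frac{MU}{W}=Z^{O(1)}M^2X^{4v-19.97}\le Z^{O(1)}X^{-0.03}.
\]
Lemma \ref{walk} now applies.
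\end{proof}

\section{Reduction to Type I and Type II sums}\label{s6}

We may assume that $\delta$ is small. Put $P_0=\exp(\lx^{2/3+\delta/2})$ and $Q_0=x^{1/(\log\log x)^2}$, and let $\varpi$ be the indicator function of the primes in $(P_0,Q_0]$. The proof of \cite[Lemma 3.1]{MT} estimates all its errors in absolute value. It provides $a_0$ supported on $[1,X]$, with $|a_0|\le\tau$, such that $\mu^\flat=-\varpi*a_0*\mu$ satisfies
\begin{equation}\label{ramare}
\sum_{y<n\le y+H}|\mu(n)-\mu^\flat(n)|\ll H\lx^{-1/3+\delta}\qquad(y\asymp x).
\end{equation}

\begin{proposition}\label{decomp}
On $[x,3x]$, each of $\Lambda,\mu,\mu^\flat$ is an integral, of total mass $\lx^{O(1)}$, of Type I, Type II and negligible functions. For $\mu^\flat$, each Type I or Type II term has a dyadic piece of $\varpi$ as a convolution factor of $\alpha$ or $\beta$.
\end{proposition}

\begin{proof}
Consider the following two classes of triples.
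\begin{enumerate}
\item[(A)] $s\le5.9$, or $3v\ge\min(s,7.01)-4.31$. This includes all triples with $v\ge0.9$.
\item[(B)] $v<0.9$, $M\le X^{8.95}$, and either $v\ge0.51$ or $M\ge X^{6.74}$. Here $s>8$.
\end{enumerate}
All these triples split, by Corollary \ref{region} and Propositions \ref{curves}(a) and \ref{near}.

Insert \eqref{split} into such a triple. The term with $\theta$ is negligible. In the other term write $r=pr_1$, and remove the condition $pr_1\in J$ by Perron's formula at height $x^3$. This costs a factor $O(\log x)$ and a twist by $(pr_1)^{it}$. We may now attach $p$ to $\alpha$ or to $\beta$, and $r_1$ is the new smooth variable.

In class (A) attach $p$ to $\alpha$. Then $s$ decreases and $v$ is unchanged, unless $M$ overtakes $N$. In that event $v$ is close to $(s-3)/2$, and so exceeds $0.9$ if $s>5.9$. In class (B) attach $p$ to $\alpha$ if $M<X^{6.74}$, and to $\beta$ otherwise. In each case the triple stays in its class until $M$ or $N$ exceeds $TZ$, and it is then of Type II. This takes $O(1/\kappa)$ steps.

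It remains to reach one of the classes. Apply Heath-Brown's identity \cite{HB} with $20$ factors to $\Lambda$ or $\mu$. Write any logarithm as an integral of indicator functions, and decompose dyadically. Each term is a convolution of $O(1)$ pieces of sizes $\asymp X^{e_i}$ with $\sum e_i=31$, and every piece with $e_i>2$ is the indicator of an interval.

If a subsum of the $e_i$ lies in $[14+\eps,17-\eps]$, the term is of Type II. If some $e_i>17-\eps$, it is of Type I. Otherwise each set of pieces is either \emph{short}, with sum below $14+\eps$, or \emph{long}, with sum above $17-\eps$. Single pieces are short, and a set is short exactly when its complement is long.

Suppose that adding one piece with $e_i\le5.9$ makes some short set long. Then $e_i>3-2\eps$. That set, the remaining pieces and the piece $e_i$ form a triple in class (A).

Otherwise the pieces with $e_i\le5.9$ never affect whether a set is short. Let $w$ be their sum, and let $b_1\ge\dots\ge b_k>5.9$ be the other exponents. Then $3\le k\le5$. We take $s=b_1$ and divide the other pieces into two short sets.
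\begin{itemize}
\item Let $k=5$. Any three $b_i$ form a long set. Use $b_2+b_3$ and $b_4+b_5+w$. Then $u<2.2$, so $3v>3s-15.6>s-4.31$, and we are in class (A).
\item Let $k\le4$ and $b_2\ge6.74$. This includes $k=3$, where $b_2+b_3$ is long. Use $b_2$ and $b_3+\dots+b_k+w$; for $k=4$ the second set is short because $b_3+b_4\le15.5$. Note that $b_2<12.55$. If the second sum is at most $13.1$, we are in class (A). Otherwise $b_2\le8.95$, and we are in class (B).
\item Let $k=4$ and $b_2<6.74$. Since $b_3+b_4+w$ is short, $w<2.2+\eps$. Use $b_2+w<8.95$ and $b_3+b_4<13.48$. Then $v>0.52$, and we are in class (A) or (B).
\end{itemize}
For $\mu^\flat$, the piece of $\varpi$ remains a convolution factor throughout.
\end{proof}

\section{Major-arc analysis}\label{s7}

By the fundamental lemma of the sieve, $\Lambda^\sharp=\lambda*1+\mathcal R$. Here $\lambda$ is divisor-bounded and supported on $[1,X]$, and $\mathcal R$ has mean modulus $O(\lx^{-A})$ on each interval of length $H$, for every $A$. Thus $\Lambda^\sharp$ may be treated as a Type I function.

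\begin{proposition}\label{major}
Let $f=\mu^\flat$, or assume GRH and let $f\in\{\mu,\Lambda-\Lambda^\sharp\}$. Let $I\subset[x,2x]$ have length at most $H$, and let $q\le\lx^A$ and $|t_0|\le x^{d+2}$. Then, for every $a$,
\[
\sum_{n\in I,\ n\equiv a\ (q)}f(n)n^{it_0}\ll H\lx^{-A}.
\]
\end{proposition}

\begin{proof}
Under GRH the sum for $\mu$ is $O(x^{1/2+o(1)})$. With the same error, the sum for $\Lambda$ is $1_{(a,q)=1}\varphi(q)^{-1}\int_Iz^{it_0}dz$. GRH implies the Lindel\"of hypothesis. So the sum of $n^{it_0}$ over a residue class to a modulus at most $qX$ equals its density times this integral, up to $O(x^{1/2+o(1)})$. By the fundamental lemma, $\lambda*1$ therefore has the same main term as $\Lambda$, up to $O(H\lx^{-A})$.

Now let $f=\mu^\flat$, and apply Proposition \ref{decomp} with a larger value of $d$. Write $I=(y_0,(1+\vartheta)y_0]$, and let $\Sigma(y)$ be the corresponding sum over $(y,(1+\vartheta)y]$. Let $B$ be large. If $|t_0|\le2T\lx^B$, partial summation reduces us to $t_0=0$, with a larger $A$. So we may assume that $t_0=0$ or $|t_0|>2T\lx^B$. We shall show for each term that, up to an arbitrary power of $\log x$, the sum $\Sigma(y_0)$ is small in the second case, and $\Sigma(y)$ is constant for $1\le y/y_0\le1+\lx^{-3B}$ in the first. For negligible terms this is clear.

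For a Type II term, put the prime and the other two variables into residue classes modulo $q$. Apply Perron's formula on the line $1+it$, with $|t|\le T\lx^B$. By Shiu's bound \cite{Shiu} the error is $H\lx^{O(1)-B}$. Where $|t-t_0|\ge\lx^B$, the Vinogradov--Korobov region bounds the polynomial over primes by $\lx^{O(1)-B}$. The other two polynomials have length at least $TZ^{1/3}$. So, as in \cite{MT}, the mean value theorem bounds this part of the integral by $H\lx^{O(1)-B}$. Nothing is left if $t_0$ is large. If $t_0=0$, the part with $|t|<\lx^B$ varies by at most $H\lx^{O(1)-B}$ over our range of $y$.

For a Type I term with $t_0=0$, sum over the smooth variable. Up to $O(1)$, the count for each $m$ varies by $O(\lx^{-3B}H/m)$, unless $y_0/m$ is within a factor $1+O(\lx^{-3B})$ of an endpoint of $J$. Since $m\ge P_0$, the Cauchy--Schwarz inequality shows that these $m$ contribute at most $H\lx^{O(1)-B}$.

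For a Type I term with $t_0$ large, replace $n^{it_0}$ by a polynomial phase of degree $d'=3d+9$. Its coefficients satisfy $|\alpha_j|\asymp|t_0|x^{-j}$ and $|\alpha_{d'}|\le H^{-d'}$. If the sum were large, Lemma \ref{inverse}(i) would give $\|q'\alpha_j\|\le\lx^CH^{-j}$ with $q'\le\lx^C$ and $C$ independent of $B$. Since $H^2=xX^3$, downward induction on $j$ gives $|\alpha_j|\le\lx^CH^{-j}$. At $j=1$ this says $t_0\ll T\lx^C$, which is false for large $B$.

This settles the case of large $t_0$. If $t_0=0$, we may replace $\Sigma(y_0)$ by the mean of $\Sigma(y)$ over our range of $y$. That mean is a long sum of $\mu^\flat$ against a weight of total variation $O(H\lx^{3B}/x)$. The Siegel--Walfisz theorem for $\mu$ bounds it as required.
\end{proof}

\section{Proofs of the theorems}\label{s8}

\begin{proof}[Proof of Theorem \ref{t2}]
Apply Proposition \ref{decomp}. Cutting $(x,x+H]$ into intervals of length at most $X^{17}$ shows that the negligible terms contribute $O(Hx^{-c})$. So if the sum exceeds $H\lx^{-A}$, some Type I or Type II term has a sum of size at least $H\lx^{-O(1)}$. Lemma \ref{inverse} and the remark after it give \eqref{tv}.

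In the linear case, some term of \eqref{tv} is at most $\lx^{O(1)}/H$. Hence
\[
\|q\alpha\|\ll q|t|/x+\lx^{O(1)}/H\le x\lx^{O(1)}/H^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t3}]
Let $f$ be as in Proposition \ref{major}. In view of \eqref{ramare}, it suffices to show that
\[
\Big|\sum_{x<n\le x+H}f(n)F(g(n)\Gamma)\Big|^*\ll H\lx^{-A}
\]
for all $A$ and all $(d,A)$-nilsequences. We follow the induction on $\dim G$ in \cite[Section 4]{MSTT}. Progressions with difference above $\lx^{O(1)}$ are handled trivially, so Proposition \ref{major} gives the case of dimension zero.

Suppose that the bound fails in some dimension and holds in all smaller ones. Expand $F$ in central characters. If the frequency of a component vanishes on a central subgroup of positive dimension, we pass to the quotient and use the inductive hypothesis. So we may assume that the centre is one-dimensional and that $F$ has a non-trivial central frequency. Then either $G$ is non-abelian, or the nilsequence is a multiple of a phase $e(Q)$.

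By Proposition \ref{decomp}, some Type I or Type II function has a sum of size at least $H\lx^{-O(1)}$ against this nilsequence. Apply Lemma \ref{inverse}. In case (i), the horizontal character gives a factorization of $g$, as in \cite{MSTT}. This cuts the interval into $\lx^{O(1)}$ progressions, on each of which the nilsequence is, up to an admissible error, one of smaller dimension. That contradicts the inductive hypothesis. In case (ii), partial summation shows that $f(n)n^{it}$ has a sum of size at least $H\lx^{-O(1)}$ over some progression. That contradicts Proposition \ref{major}.
\end{proof}

\end{document}
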